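\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

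\begin{document}

\title[Hilbert Irreducibility on Log Calabi--Yau Surfaces]{Hilbert Irreducibility on Log Calabi--Yau Surfaces and on Varieties Containing a Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the potential weak Hilbert property for integral points on every smooth variety containing a dense open torus, and on every log Calabi--Yau surface with nonempty boundary. In particular, integral points are potentially not thin on every nonproper log K3 surface, as predicted by Corvaja and Zannier.
\end{abstract}

\maketitle

\section{Introduction}\label{SECINTRO}

Hilbert's irreducibility theorem says that finitely many covers of the line cannot account for all the integers. On other varieties, \'etale covers must be set aside because of the Chevalley--Weil theorem. P. Corvaja and U. Zannier proposed that they are the only obstacle once the points are dense \cite{CZ1}. For integral points, this has been studied on tori and linear groups in \cite{Cor,Z}, on toric varieties in \cite{M}, and on surfaces in \cite{Co1,Co2}; see also \cite{L} and the survey \cite{FJ}.

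\begin{defn}
Let $U$ be a smooth variety over a number field $K$. A set $\Sigma\subset U(K)$ is {\em thin} (resp.\ {\em strongly thin}) if there are finitely many covers $\pi_j:Y_j\to U$ of degree at least $2$ (resp.\ ramified covers) such that $\Sigma\setminus\bigcup\pi_j(Y_j(K))$ is not Zariski dense.

We say that $U$ has the {\em potential Hilbert property} (resp.\ {\em potential weak Hilbert property}) if, after a finite extension of $K$, it has a model $\CU$ over some ring of $S$-integers such that $\CU(\CO_S)$ is not thin (resp.\ not strongly thin).
\end{defn}

The two properties agree when $U$ is simply connected. The conjectures of Corvaja--Zannier and F. Campana \cite{Ca} (see \cite[Conjecture 1.7]{CDJLZ} for the proper case and \cite{Co2} for integral points) predict an affirmative answer to the following.

\begin{question}\label{MAINQUESTION}
Does every log Calabi--Yau variety have the potential weak Hilbert property?
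\end{question}

Here a {\em log Calabi--Yau} variety is a complement $U=X\setminus D$, where $X$ is smooth and projective, $D$ has normal crossings and $K_X+D\sim0$. As in \cite{H}, a simply connected log Calabi--Yau surface is called a {\em log K3} surface.

For del Pezzo surfaces $X$, potential density of integral points is due to F. Beukers, B. Hassett and Yu.\ Tschinkel, and S. Coccia \cite{B,HT,Co2}. Coccia also proved the potential Hilbert property when $X$ is a del Pezzo surface and $U$ is simply connected \cite{Co1,Co2}. These pairs form finitely many families, while log K3 surfaces form infinitely many. We answer Question \ref{MAINQUESTION} for all surfaces with boundary.

\begin{thm}\label{THMSURFACE}
Every log Calabi--Yau surface $X\setminus D$ with $D\ne0$ over a number field has the potential weak Hilbert property. In particular, every log K3 surface with $D\neq0$ has the potential Hilbert property.
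\end{thm}

Over $\ol K$, such a pair $(X,D)$ is of one of three types (Lemma \ref{LEMTYPES}):
\begin{description}
\item[Type A] $X$ is rational and $D$ is a cycle of rational curves;
\item[Type B] $X$ is rational and $D$ is a smooth curve of genus one;
\item[Type C] $X$ is ruled over a curve of genus one and $D$ consists of two disjoint sections.
\end{description}
Type B reduces quickly to Coccia's theorem, and type C can be treated fiber by fiber. The essential case is type A, where $U$ contains a torus. It follows from our main theorem, which holds in every dimension and needs no condition on the canonical class.

Suppose that $U$ contains $T=\Gm^n$ as an open subset. Since $T$ is affine, $B=U\setminus T$ is a divisor, which we take to be reduced. Let $B_1,\dots,B_r$ be its components and $\CB_i$ their closures in a model $\CU$. We call $x\in\CU(\CO_S)\cap T(K)$ {\em $m$-full} if its intersection number with each $\CB_i$, at each prime outside $S$, is either $0$ or at least $m$.

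\begin{thm}[Varieties containing a torus]\label{THMMAIN}
Let $U$ be a smooth variety over a number field $K$ containing $T=\Gm^n$ as an open subset, and let $\CU$ be a model of $U$. Suppose that every component of $B=U\setminus T$ has a $K$-point at which $B$ is smooth. Then there is a finite set of places $S$ such that, for every $m\ge1$, the set of $m$-full points of $\CU(\CO_S)$ is not strongly thin in $U$.
\end{thm}

The hypothesis on $B$ always holds after a finite extension. So we obtain:

\begin{cor}\label{CORPOT}
Let $U$ be a smooth variety over a number field $K$ such that $U_{\ol K}$ contains a dense open torus. Then $U$ has the potential weak Hilbert property. If $U$ is simply connected, it has the potential Hilbert property.
\end{cor}

The action of $T$ is not required to extend to $U$. Thus the corollary applies to cluster varieties, and to all log Calabi--Yau varieties obtained by blowing up a toric variety along its boundary \cite{GHK2}. When $U$ is proper, Theorem \ref{THMMAIN} shows that the Campana points are not thin, for every orbifold structure with finite multiplicities supported on $B$. For earlier results on this question, see \cite{NS} and, in the toric case, \cite{M}.

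Covers that ramify over $T$ are dealt with by Siegel's theorem. The difficulty lies in those that ramify only over $B$, since finitely many of them can absorb all of $T(\CO_S)$. To escape from them we need integral points that meet each $B_i$ at a new prime, with contact order prime to the degrees of the covers. If $B_i$ is not toric, meeting it imposes congruences of high order on $S$-units. We cannot solve these in general, for nothing is known to prevent the prime from being of Wieferich type. The way out is to select the primes first and the contact order afterwards. The order is taken very large and very divisible, but still prime to the degrees.

For varieties given by exchange relations, neither $K$ nor $S$ has to be enlarged, as long as there is a unit of infinite order.

\begin{thm}\label{THMEXCHANGE}
Suppose that $\CO_S^*$ is infinite. Let $r\le n$ and let $P_1,\dots,P_r\in\CO_S[x_1,\dots,x_n]$. Assume that each $P_i$ is independent of $x_i$, has at least two terms, and defines a smooth subscheme of $\Gm^n$ over $K$. Let $\CU$ be the open part of
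\begin{equation}\label{EQEXCHANGE}
\{x_iy_i=P_i(x)\text{ for }1\le i\le r\}\subset\A^{n+r}_{\CO_S}
\end{equation}
where $x_{r+1}\cdots x_n\ne0$ and at most one of $x_1,\dots,x_r$ vanishes. Then $\CU(\CO_S)$ is not strongly thin in $\CU_K$. If $r=n$, it is not thin.
\end{thm}

Here is the plan of the paper. In \S\ref{SECCRITERION} we give a criterion in terms of contact orders for a set not to be strongly thin. Theorems \ref{THMMAIN} and \ref{THMEXCHANGE} are deduced from it in \S\ref{SECMAIN} and \S\ref{SECEXCHANGE}. Theorem \ref{THMSURFACE} is proved in \S\ref{SECSURFACE}, and \S\ref{SECEXAMPLES} contains further applications.

\subsection{Remarks on Question \ref{MAINQUESTION}}

The word ``potential'' cannot be dropped from the conjecture for integral points: Corvaja and Zannier have recently found a simply connected affine surface whose $\BZ$-points are dense but thin \cite[Theorem 1.9]{CZ2}. The condition $D\ne0$ in Theorem \ref{THMSURFACE} excludes projective K3 surfaces, about which our method says nothing. One can also ask Question \ref{MAINQUESTION} for all surfaces of log Kodaira dimension zero. We settle a class of these in Proposition \ref{PROPAFFINE}, but not all of them. For instance, we do not treat arbitrary partial compactifications of the complement of a smooth plane cubic.

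\subsection*{Convention and terminology}

Varieties are separated and geometrically integral, and ``simply connected'' refers to the \'etale fundamental group over $\ol K$. A {\em cover} is a finite surjective morphism from a normal variety; it is {\em ramified} if it is not \'etale. By purity of the branch locus, a ramified cover of a smooth variety is ramified over the generic point of some prime divisor.

The letter $S$ denotes a finite set of places of $K$ containing the archimedean ones. A {\em model} is a flat separated scheme of finite type over some $\CO_S$ with the given generic fiber. We keep its name when $S$ is enlarged. An irreducible rational curve with one node counts as a cycle of rational curves.

We write $N=\BZ^n$ for the lattice of cocharacters of $T=\Gm^n$, and $w(s)=(s^{w_1},\dots,s^{w_n})$ for $w\in N$. For a prime $\fp$ and $x\in T(K_\fp)$, the vector of valuations of the coordinates is $v_\fp(x)\in N$.

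By {\em Siegel's theorem} we mean that a smooth affine curve of negative Euler characteristic has finitely many $S$-integral points.

\section{Covers of a torus}\label{SECCRITERION}

Let us first record the standard consequence of Siegel's theorem for covers with horizontal ramification (cf.\ \cite{CZ1,Co1}).

\begin{lem}\label{LEMSIEGEL}
Let $V\to Z$ be a $\Gm$-torsor over a smooth variety, and let $\pi:Y\to V$ be a cover that is not \'etale over the generic fiber. There is a dense open set $Z^\circ\subset Z$ such that $\Gamma x\cap\pi(Y(K))$ is finite for every $x\in V(K)$ over $Z^\circ$ and every finitely generated subgroup $\Gamma\subset K^*$.
\end{lem}

\begin{proof}
We may assume that $V=Z\times\Gm$. The generic fiber of $Y\to Z$ is a smooth integral curve over $K(Z)$, finite and ramified over $\Gm$. Its geometric components are conjugate, so all of them are ramified. Spread out these components, and a ramification point on each, over a finite extension of $K(Z)$. We find a dense open set $Z^\circ$ over which every geometric fiber $Y_z$ is a disjoint union of smooth connected curves, each finite and ramified over $\Gm$. By the Riemann--Hurwitz formula, each of these curves has negative Euler characteristic.

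If $x$ lies over $z\in Z^\circ(K)$, then $\Gamma x\subset\Gm(\CO_S)$ for some $S$. As $\pi$ is finite, the $K$-points of $Y_z$ over $\Gamma x$ are $S$-integral on a fixed affine model. There are finitely many of them by Siegel's theorem.
\end{proof}

Now let $U$ be a smooth variety containing $T=\Gm^n$ as an open subset. Each component $B_i$ of $U\setminus T$ determines a cocharacter $w_i\in N$ by the rule
\begin{equation}\label{EQW}
\langle\chi,w_i\rangle=\ord_{B_i}(\chi)\quad\text{for all characters }\chi\text{ of }T.
\end{equation}

\begin{lem}\label{LEMETALE}
Let $\pi:Y\to U$ be a cover that is \'etale over $T$ and has a $K$-point over $a\in T(K)$. There is a sublattice $N'\subset N$ of index $\deg\pi$ such that
\begin{enumerate}
\item $v_\fp(x)-v_\fp(a)\in N'$ for all $x\in T(K)\cap\pi(Y(K))$ and all primes $\fp$;
\item $\pi$ is ramified if and only if $w_i\notin N'$ for some $i$.
\end{enumerate}
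\end{lem}

\begin{proof}
We have $\pi_1(T,a)=(N\otimes\widehat\BZ(1))\rtimes\Gal(\ol K/K)$. A cover with a rational point over $a$ corresponds to an open subgroup containing the second factor, and hence to a sublattice $N'$ of finite index. So $\pi^{-1}(T)\to T$ is the isogeny $T'=N'\otimes\Gm\to T$ followed by translation by $a$. This gives (1).

Let $d=\deg\pi$. The field $K(Y)$ is generated over $K(U)$ by the characters $\chi'$ of $T'$. The function $(\chi')^d$ is a constant times a character of $T$, and has order $d\langle\chi',w_i\rangle$ along $B_i$. Therefore $\pi$ is unramified over the generic point of $B_i$ exactly when all $\langle\chi',w_i\rangle$ are integers, that is, when $w_i\in N'$. Now (2) follows from purity.
\end{proof}

The two lemmas combine into the following criterion.

\begin{prop}\label{PROPCRITERION}
Let $\Sigma\subset T(K)$ and let $\CO_S^*$ be infinite. Suppose that for every integer $M\ge1$ and every finite set $\CP$ of primes there are a point $x\in T(K)$, a subgroup $\Gamma\subset\CO_S^*$ of finite index and an integer $e$ prime to $M$ such that
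\begin{itemize}
\item $x\Gamma^n\subset\Sigma$, and
\item for each $i$ there is a prime $\fp_i\notin S\cup\CP$ with $v_{\fp_i}(x)=ew_i$.
\end{itemize}
Then $\Sigma$ is not strongly thin in $U$.
\end{prop}

Here and below, $\Gamma^n$ denotes the subgroup $\Gamma\times\dots\times\Gamma$ of $T(K)$.

\begin{proof}
Let $\pi_j:Y_j\to U$ be finitely many ramified covers. We discard those without a $K$-point over $T$.

For each $\pi_j$ that is \'etale over $T$, choose $a_j$ and $N_j'$ as in Lemma \ref{LEMETALE}. Let $M$ be the product of the degrees of these covers, and let $\CP$ be the set of primes with $v_\fp(a_j)\ne0$ for some $j$. Take $x$, $\Gamma$ and $e$ as in the hypothesis and put $\Omega=x\Gamma^n$. This set is Zariski dense, since $\Gamma$ is infinite.

For each such $j$ there is an $i$ with $w_i\notin N_j'$. Since $e$ is invertible on $N/N_j'$, every $y\in\Omega$ satisfies
\begin{equation}
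v_{\fp_i}(y)-v_{\fp_i}(a_j)=ew_i\notin N_j'.
\end{equation}
So no point of $\Omega$ lifts to $Y_j(K)$.

Each of the other covers is ramified over a prime divisor $R_j\subset T$. The cocharacters whose images preserve $R_j$ form a sublattice of rank less than $n$. Choose a primitive $\lambda\in N$ outside all these sublattices. Then each $R_j$ dominates $T/\lambda(\Gm)$. By Lemma \ref{LEMSIEGEL}, there is a dense open set $W\subset T$ such that, for $y\in\Omega\cap W$, only finitely many of the points $y\lambda(u)\in\Omega$ with $u\in\Gamma$ lift to one of these covers. Hence the closure of $\Omega\setminus\bigcup\pi_j(Y_j(K))$ contains the curve $y\lambda(\Gm)$. In particular, it contains the dense set $\Omega\cap W$.
\end{proof}

\section{Proof of Theorem \ref{THMMAIN}}\label{SECMAIN}

\subsection{The choice of primes}

We do not try to find primes at which the $S$-units are dense in the local units. The following weaker statement is enough.

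\begin{lem}\label{LEMPRIMES}
Given $K$ and $r\ge1$, there is a finite set of places $S_0$ with the following property. For every $S\supset S_0$, every $M\ge1$ and every finite set $\CP$, there are distinct primes $\fp_1,\dots,\fp_r\notin S\cup\CP$ such that
\begin{enumerate}
\item the closure $H_i$ of $\CO_S^*$ in the group $\CO_{\fp_i}^*$ of units of $K_{\fp_i}$ is open, of index prime to $M$;
\item $\CO_S^*$ is dense in $H_1\times\dots\times H_r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d$ be the product of the primes dividing twice the discriminant of $K$. Fix distinct rational primes $q_1,\dots,q_r>d+1$, and let $S_0$ consist of the archimedean places and the places over the $q_j$. Put
\begin{equation}
K_0=K(\mu_d),\qquad F=K_0(q_1^{1/d},\dots,q_r^{1/d}).
\end{equation}
The field $K_0$ is unramified over $\BQ$ outside $d$. So $\Gal(F/K_0)=\mu_d^r$ by Kummer theory. For a prime $\ell\nmid d$, the ramification index of $F/\BQ$ above $\ell$ is $d$ if $\ell$ is one of the $q_j$, and $1$ otherwise. In both cases it is less than $\ell-1$. Let $\sigma_i\in\Gal(F/K_0)$ multiply $q_i^{1/d}$ by a primitive $d$-th root of unity and fix $q_j^{1/d}$ for $j\ne i$.

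We choose $\fp_i$, of residue characteristic $p_i$, by induction on $i$. Let $\Lambda_i$ be the set of primes $\ell\nmid d$ that divide $M\prod_{j<i}p_j(p_j-1)$. We claim that $\sigma_i$ extends to an automorphism of $F(\mu_\ell:\ell\in\Lambda_i)$ acting nontrivially on $\mu_\ell$ for every $\ell\in\Lambda_i$. Indeed, adjoin the $\mu_\ell$ one at a time. Each step is a proper extension, because it raises the ramification index above $\ell$ to at least $\ell-1$. So at each step the automorphism has at least two extensions. They differ on $\mu_\ell$, and one of them is nontrivial there.

By Chebotarev's theorem, this automorphism is a Frobenius element over $K$ for infinitely many primes $\fp_i$ with $K_{\fp_i}=\BQ_{p_i}$. We pick one outside $S\cup\CP$, with $p_i$ greater than $d$, $M$ and all the earlier $p_j$. Then
\begin{itemize}
\item $p_i\not\equiv1\pmod\ell$ for $\ell\in\Lambda_i$;
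\item for every prime $\ell\mid d$ we have $p_i\equiv1\pmod\ell$, and $q_j$ is an $\ell$-th power modulo $p_i$ if and only if $j\ne i$.
\end{itemize}

Let $H$ be the closure of $\CO_S^*$ in $G=\prod\BZ_{p_i}^*$. These groups are the products of their pro-$\ell$ parts, which we examine separately.

If $\ell\mid d$, the elements $q_1,\dots,q_r$ generate $G$ modulo $\ell$-th powers. So $H$ contains the whole pro-$\ell$ part of $G$.

If $\ell\nmid d$, then $\ell$ divides $p_i(p_i-1)$ for at most one $i$: if it does so for $j$, then $\ell\in\Lambda_i$ and $\ell<p_i$ for all $i>j$. Thus the pro-$\ell$ part of $G$ lies in a single factor. If in addition $\ell\mid M$, it is trivial for the same reason.

In each case $H$ and $\prod H_i$ have the same pro-$\ell$ part, which proves (2). Each $H_i$ is an infinite closed subgroup of $\BZ_{p_i}^*$, so it is open. It contains the pro-$\ell$ part of $\BZ_{p_i}^*$ for all $\ell\mid M$, which proves (1).
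\end{proof}

\subsection{Transverse arcs}

We now fix $S$. If $B$ is empty, the theorem follows from Proposition \ref{PROPCRITERION} with $\Sigma=T(\CO_S)$, so let $r\ge1$. Choose $b_i\in B_i(K)$ at which $B$ is smooth. There are \'etale coordinates $z_1,\dots,z_n$ on an affine neighborhood of $b_i$, vanishing at $b_i$, in which $B$ is given by $z_1=0$. By spreading out, we may take $S\supset S_0$ so large that
\begin{itemize}
\item $\CO_S$ is a principal ideal domain;
\item $\CU\setminus\bigcup\CB_i$ is the torus $\CT=\Gm^n$ over $\CO_S$;
\item each $b_i$ extends to a section of an affine open set $\CV_i\subset\CU$ that is disjoint from $\CB_j$ for $j\ne i$;
\item the coordinates define an \'etale map $\CV_i\to\A^n_{\CO_S}$ sending this section to the origin, and $\CB_i\cap\CV_i=\{z_1=0\}$.
\end{itemize}
None of this depends on $m$ or on any cover.

By Hensel's lemma, $(s,0,\dots,0)$ lifts to a morphism $\gamma_i:\Spec\CO_S[[s]]\to\CV_i$ through $b_i$. It maps the locus $s\ne0$ into $\CT$. So the coordinates of $T$ pull back to units of $\CO_S[[s]][1/s]$, and
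\begin{equation}\label{EQARC}
\gamma_i(s)=w_i(s)\,c_i\,g_i(s)\quad\text{with }c_i\in T(\CO_S),\quad g_i\in(1+s\CO_S[[s]])^n.
\end{equation}
The cocharacter here is the one in \eqref{EQW}, because the divisor of a character is supported on $B$ and $\gamma_i$ is transverse to $B$.

Let $\fp\notin S$ and let $s\in K_\fp$ have valuation $e>0$. Then $\gamma_i(s)$ belongs to the set $W_{i,\fp,e}$ of points $x\in T(K_\fp)\cap\CU(\CO_\fp)$ satisfying
\begin{equation}\label{EQTUBE}
v_\fp(x)=ew_i,\qquad(x\cdot\CB_i)_\fp=e,\qquad(x\cdot\CB_j)_\fp=0\text{ for }j\ne i.
\end{equation}
This set is open in $T(K_\fp)$, since $\CU(\CO_\fp)$ is open and the three functions in \eqref{EQTUBE} are locally constant.

\subsection{Integral points of prescribed contact}

\begin{proof}[Proof of Theorem \ref{THMMAIN}]
We apply Proposition \ref{PROPCRITERION} to the set $\Sigma$ of $m$-full points. Given $M$ and $\CP$, let $\fp_i$ and $H_i$ be as in Lemma \ref{LEMPRIMES}. Put
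\begin{equation}\label{EQE}
e=(M+1)^k\prod_{i=1}^r[\CO_{\fp_i}^*:H_i],
\end{equation}
with $k$ so large that $e\ge m$ and $1+\fp_i^e\CO_{\fp_i}\subset H_i$ for all $i$. By Lemma \ref{LEMPRIMES}(1), $e$ is prime to $M$.

Let $\varpi_i$ generate $\fp_i\CO_S$, and set
\begin{equation}
s_i=\varpi_i^e,\qquad x_0=w_1(s_1)w_2(s_2)\cdots w_r(s_r)\in T(K).
\end{equation}
By \eqref{EQARC}, we have in $T(K_{\fp_i})$
\begin{equation}\label{EQRATIO}
x_0^{-1}\gamma_i(s_i)=c_i\cdot g_i(s_i)\cdot\prod_{j\ne i}w_j(\varpi_j)^{-e}.
\end{equation}
All three factors on the right have their coordinates in $H_i$. For the first, they are $S$-units. For the second, they lie in $1+\fp_i^e\CO_{\fp_i}$. For the third, they are $e$-th powers of elements of $\CO_{\fp_i}^*$, and the index of $H_i$ divides $e$.

By Lemma \ref{LEMPRIMES}(2), a single $t\in T(\CO_S)$ approximates \eqref{EQRATIO} for all $i$ as closely as we wish. So we can arrange that $x=x_0t$ lies in $W_{i,\fp_i,e}$ for all $i$. The same then holds for every point of $x\Gamma^n$, where $\Gamma$ is the group of $S$-units congruent to $1$ modulo a high power of $\fp_1\cdots\fp_r$.

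At every other prime $\fp\notin S$, the points of $x\Gamma^n$ lie in $\CT(\CO_\fp)$. They are therefore integral at all primes outside $S$, and they are $m$-full by \eqref{EQTUBE}. Thus $x\Gamma^n\subset\Sigma$ and $v_{\fp_i}(x)=ew_i$, as required.
\end{proof}

\section{Proof of Theorem \ref{THMEXCHANGE}}\label{SECEXCHANGE}

Here we are not free to enlarge $S$. On the other hand, only congruences of first order occur, and we can take $e=1$.

\begin{lem}\label{LEMMANYPRIMES}
Let $f\in\CO_S[u,u^{-1}]$ have at least two terms, and let $\Gamma\subset\CO_S^*$ be an infinite subgroup. Then the nonzero values of $f$ on $\Gamma$ have arbitrarily many prime divisors in $\CO_S$.
\end{lem}

\begin{proof}
Let $u_0\in\Gamma$ with $f(u_0)\ne0$. Infinitely many $u\in\Gamma$ are congruent to $u_0$ modulo $f(u_0)$, and for these $f(u_0)$ divides $f(u)$. The curve $\Gm\setminus\{f=0\}$ has negative Euler characteristic. By Siegel's theorem, for all but finitely many of these $u$, the value $f(u)$ is nonzero and has a prime divisor that does not divide $f(u_0)$. The lemma follows by induction.
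\end{proof}

\begin{proof}[Proof of Theorem \ref{THMEXCHANGE}]
The generic fiber $U$ is covered by the $r$ open sets
\begin{equation}
\{x_iy_i=P_i\}\subset\A^2\times\Gm^{n-1},
\end{equation}
on which all $x_j$ with $j\ne i$ are invertible. So it is a smooth variety containing $T=\{x_1\cdots x_n\ne0\}$. The cocharacters \eqref{EQW} attached to the components of $U\setminus T$ are the first $r$ standard basis vectors of $N$.

Call $x\in T(K)\cap\CO_S^n$ {\em admissible} if its coordinates are pairwise coprime, $x_i$ divides $P_i(x)$ for $i\le r$, and $x_i$ is a unit for $i>r$. Such a point belongs to $\CU(\CO_S)$. If $\Gamma_x$ is the group of $S$-units congruent to $1$ modulo $x_1\cdots x_r$, then all points of $x\Gamma_x^n$ are admissible as well. By Proposition \ref{PROPCRITERION}, it suffices to find, for a given finite set $\CP$, an admissible $x$ such that each of $x_1,\dots,x_r$ has valuation $1$ at some prime outside $S\cup\CP$.

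We start from $(1,\dots,1)$ and treat one coordinate at a time. Suppose that $x$ is admissible, that $x_1,\dots,x_{i-1}$ have the required property and that $x_i,\dots,x_n$ are units. Let $a=x_1\cdots x_{i-1}$, and let $h$ be the order of the ray class group of $\CO_S$ modulo $a$.

Choose $\lambda\in N$ taking distinct values on the monomials of $P_i$, and apply Lemma \ref{LEMMANYPRIMES} to $f(u)=P_i(x\lambda(u))$ and $\Gamma_x$. After moving $x$ within $x\Gamma_x^n$, we may assume that $P_i(x)$ is divisible by $h$ distinct primes of $\CO_S$ that lie outside $\CP$ and do not divide $a$. By the pigeonhole principle, a nonempty subproduct of these primes is trivial in the ray class group. It is therefore generated by some $b\in\CO_S$ with $b\equiv1\pmod a$.

Replace $x_i$ by $bx_i$. This leaves $P_i(x)$ unchanged, and it leaves $P_j(x)$ unchanged modulo $a$ for $j<i$. So the new point is admissible, and its $i$-th coordinate has the required property.

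Finally, if $r=n$, the cocharacters $w_i$ generate $N$. By Lemma \ref{LEMETALE}(2), every cover of degree at least $2$ with a $K$-point over $T$ is ramified. Hence $\CU(\CO_S)$ is not thin.
\end{proof}

\section{Proof of Theorem \ref{THMSURFACE}}\label{SECSURFACE}

In this section we argue over $\ol K$, and enlarge $K$ so that all the surfaces, curves and maps involved are defined over it.

\begin{lem}\label{LEMTYPES}
If $X\setminus D$ is a log Calabi--Yau surface with $D\ne0$, then $(X,D)$ is of type A, B or C.
\end{lem}

\begin{proof}
By adjunction, each connected component of $D$ is a smooth curve of genus one or a cycle of rational curves. We use the exact sequence
\begin{equation}\label{EQSEQ}
0\to\CO_X(K_X)\to\CO_X\to\CO_D\to0.
\end{equation}
If $X$ is rational, it shows that $D$ is connected, and we have type A or B.

Otherwise $X$ is ruled over a curve $C$ of positive genus, since $-K_X$ is effective and nonzero. The fibers are trees of rational curves, so $D$ contains no cycle. Thus the components of $D$ have genus one and dominate $C$, which has genus one as well. The map $H^1(\CO_X)=H^1(\CO_C)\to H^1(\CO_D)$ is injective, and its cokernel has dimension one by \eqref{EQSEQ}. So $D$ has two components. They are sections, because $D$ has degree $2$ on a fiber.
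\end{proof}

We will use repeatedly that a $(-1)$-curve not contained in $D$ meets $D$ transversely at one point. Contracting it gives another log Calabi--Yau pair, whose interior is an open subset of $U$.

\subsection{Surfaces of type A}\label{SSECA}

By \cite[Proposition 1.3]{GHK1}, after some blowups at nodes of $D$ there is a birational morphism from $X$ to a smooth toric surface that maps $D$ isomorphically onto the toric boundary. Blowups at nodes do not change $U$. So $U$ contains a torus, and Corollary \ref{CORPOT} applies.

\subsection{Surfaces of type B}

We need the following special case of the main result of \cite{Co2}.

\begin{thm}[S. Coccia]\label{THMCOCCIA}
Let $D$ be a smooth anticanonical curve on a smooth del Pezzo surface $X$ over a number field. If $X\setminus D$ is simply connected, it has the potential Hilbert property.
\end{thm}

This applies to $X=\BF_1$. Indeed, $\BF_1\setminus D$ contains the complement of a smooth plane cubic. That complement has fundamental group $\BZ/3$, and its universal cover ramifies along the exceptional curve of $\BF_1$.

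Suppose first that $X$ is not minimal. Then it dominates the blowup of a minimal surface $X_0$ at a point of a smooth anticanonical curve. The surface $X_0$ is $\PP^2$, $\BF_0$ or $\BF_2$, and in the last case the curve misses the negative section. In all three cases the blowup dominates $\BF_1$. So $U$ contains the complement of a smooth anticanonical curve in $\BF_1$. A set that is not thin in an open subset is not thin in $U$. Hence $U$ has the potential Hilbert property.

Suppose now that $X$ is $\PP^2$, $\BF_0$ or $\BF_2$. Then $D$ is divisible in $\Pic(X)$ by $3$, $2$ or $2$, respectively. Let $X'\to X$ be the cyclic cover of this degree branched along $D$, and let $D'$ be the ramification curve. The pair $(X',D')$ is of type B by Lemma \ref{LEMTYPES}. It is not minimal, as $K_{X'}^2$ is $3$ or $4$. So the integral points of $U'=X'\setminus D'$ are potentially not thin.

Their images in $U$ are integral once $S$ is large enough. Since $U'\to U$ is \'etale, a ramified cover of $U$ pulls back to a disjoint union of ramified covers of $U'$, apart from components without rational points. Therefore these images are not strongly thin.

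\subsection{Surfaces of type C}

Contracting $(-1)$-curves in the fibers, we reach a $\PP^1$-bundle $X_0\to C$ with two disjoint sections. Their complement is a $\Gm$-torsor $U_0\subset U$ over $C$. If $X\ne X_0$, then $X$ dominates the blowup of $X_0$ at a point lying over some $c\in C$, on the section that we take as the zero section.

Choose $K$ and $S$ so that $C(K)$ and $\CO_S^*$ are infinite, $\CO_S$ is a principal ideal domain and the whole configuration spreads out over $\CO_S$. Over each $P\in C(K)=C(\CO_S)$ the torsor is trivial, so it has an integral point $x_P$. The points $\xi x_P$ with $\xi\in\CO_S^*$ are integral. If $X\ne X_0$ and $P\ne c$, more is true:
\begin{equation}\label{EQDIVIDES}
\xi x_P\text{ is integral on }U\text{ if }0\ne\xi\in\CO_S\text{ and }P\equiv c\pmod\xi.
\end{equation}
Indeed, let $z$ be a local equation of $c$. On the blowup, the complement of the proper transform of the zero section is the chart where $z/\xi$ is regular.

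Let $Y_j\to U$ be finitely many ramified covers. We will find, for infinitely many $P$, a coset $\xi\CO_S^*x_P$ of integral points that do not lift to any of those $Y_j$ that are \'etale over the generic fiber of $U_0\to C$. By Lemma \ref{LEMSIEGEL}, for almost all such $P$ only finitely many points of this coset lift to the other covers. The remaining points are then dense, and the proof will be complete.

So assume that every $Y_j$ is \'etale over the generic fiber. Let $C_j$ be the smooth projective curve whose function field is the algebraic closure of $K(C)$ in $K(Y_j)$. If $C_j$ has genus at least $2$, then by Faltings' theorem $Y_j(K)$ lies over finitely many points of $C$, and we discard $Y_j$. Otherwise $C_j\to C$ is \'etale. The generic fiber of $Y_j\to C_j$ is a geometrically connected \'etale cover of $\Gm$. Its completion has genus zero and has a single point over each of $0$ and $\infty$. Hence
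\begin{equation}\label{EQKUMMER}
K(Y_j)=K(C_j)(\eta),\qquad\eta^{d_j}=g_j\tau,
\end{equation}
where $\tau$ is a coordinate on the generic fiber of $U_0\to C$ and $g_j\in K(C_j)^*$. We have $d_j\ge2$, since otherwise $Y_j=U\times_CC_j$ would be \'etale over $U$.

Suppose that $X\ne X_0$. By \eqref{EQKUMMER}, for almost all $P$, the $\xi\in K^*$ such that $\xi x_P$ lifts to $Y_j(K)$ lie in at most $\deg(C_j/C)$ classes modulo $d_j$-th powers. Fix $k$ distinct primes of $\CO_S$, where $2^k>\sum_j\deg(C_j/C)$. Infinitely many $P$ are congruent to $c$ modulo all of them. The $2^k$ products of subsets of their generators satisfy \eqref{EQDIVIDES}, and they are distinct modulo $S$-units and $d_j$-th powers, for every $j$. So one of these products $\xi$ gives the required coset.

Suppose that $X=X_0$. The divisor of $g_j\tau$ on $U\times_CC_j$ is the pullback of a divisor $\Delta_j$ on $C_j$. As $Y_j$ is ramified, the coefficient in $\Delta_j$ of some closed point $Q_j$ is not divisible by $d_j$. Let an integral point of $U$ lift to a point of $Y_j(K)$ lying over $Q\in C_j(K)$, with $Q$ outside the support of $\Delta_j$. By \eqref{EQKUMMER}, $(Q\cdot\Delta_j)_\fp$ is divisible by $d_j$ for all $\fp$ outside a fixed finite set. Outside a larger finite set, the components of $\Delta_j$ have disjoint reductions. There $(Q\cdot Q_j)_\fp$ is divisible by a fixed integer greater than $1$.

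Thus $Q$ is an integral point on an orbifold curve of genus one with a nontrivial orbifold point. An orbifold curve of negative Euler characteristic has finitely many integral points over any number field \cite{D}. So for almost all $P$, the coset $\CO_S^*x_P$ has the required property. This finishes the proof of Theorem \ref{THMSURFACE}.\qed

\section{Further applications}\label{SECEXAMPLES}

\subsection{Affine surfaces of log Kodaira dimension zero}

Since Theorem \ref{THMMAIN} allows arbitrary divisors to be added to the torus, it also reaches surfaces on which the volume form has zeros.

\begin{prop}\label{PROPAFFINE}
Let $U=X\setminus D$ be an affine surface over a number field, with $X$ smooth and projective and $D$ a simple normal crossing divisor. Suppose that $\kappa(K_X+D)=0$, that $h^0(K_X+D)=1$ and that all geometric components of $D$ are rational. Then $U$ has the potential weak Hilbert property.
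\end{prop}

\begin{proof}
We work over $\ol K$. The minimal model program and abundance for log surfaces \cite{F} give a birational morphism $f:X\to X'$ such that, with $D'=f_*D$, the pair $(X',D')$ is dlt and $K_{X'}+D'\sim_\BQ0$. This divisor has a nonzero section, so $K_{X'}+D'\sim0$. A dlt surface pair with Cartier log canonical divisor is log smooth along its boundary.

Since $U$ is affine, $D$ is connected, supports an ample divisor and meets every curve on $X$. Hence $f(D)=D'$, and $f$ is an isomorphism over $X'\setminus D'$. It follows that $X'\setminus D'$ is a log Calabi--Yau surface contained in $U$. Its boundary has rational components, so it is of type A and contains a torus by \S\ref{SSECA}. Now apply Corollary \ref{CORPOT}.
\end{proof}

\subsection{Powerful values of forms}

Let $n\ge2$ and let $G\in\BZ[x_1,\dots,x_n]$ be a form of degree $n+1$ that is not divisible by any $x_i$. Put
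\begin{equation}
F=x_0x_1\cdots x_n+G(x_1,\dots,x_n).
\end{equation}
For $n=2$ this is a nodal cubic. The complement of $Fx_1\cdots x_n=0$ in $\PP^n$ is a torus, with coordinates $x_2/x_1,\dots,x_n/x_1$ and $F/x_1^{n+1}$. All components of its boundary are rational over $\BQ$. By Theorem \ref{THMMAIN}, there is a finite set $S$ with the following property. For every $m$, the primitive integer vectors $x$ such that $p^m\mid F(x)$ for all primes $p\notin S$ dividing $F(x)$ form a subset of $\PP^n(\BQ)$ that is not thin.

\subsection{The surfaces $xyz=G(x,y)$}

Let $G\in\BZ[x,y]$. Suppose that each of $G(x,0)$ and $G(0,y)$ has at least two terms and no repeated nonzero root. If $x$ and $y$ are coprime, $x\mid G(0,y)$ and $y\mid G(x,0)$, then $xy\mid G(x,y)$. So Theorem \ref{THMEXCHANGE} with $r=n=2$ shows that, for every prime $p$, the solutions of $xyz=G(x,y)$ in $\BZ[1/p]$ are not thin in the smooth locus of this surface.

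\end{document}
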